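# The Szegő projection on finite preimages of strongly pseudoconvex domains

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Definitions and statement of results
3. Division estimates for polynomial maps
4. Analysis on the model domains
5. Geometry on $M$
6. Transference from the models to $M$
7. Estimates for the Szegő kernel
8. Examples

References

## 1. Introduction

We prove that the Szegő projection of every smoothly bounded sum-of-squares domain, in any dimension, is a Calderón–Zygmund operator, provided the boundary carries the measure defined by its Levi form. Nothing is assumed about the eigenvalues or eigenvectors of that form. The statement is false for surface measure, and for every other power of the Levi determinant.

**1.1. Background.** Nagel and Stein [NS], following Fefferman, distinguish three levels in the study of the $\bar\partial_b$-complex: smoothness, $L^p$ and Hölder estimates, and a theory of singular integrals that accounts for those estimates. For the Szegő projection, the third level has been reached for strongly pseudoconvex domains [PS] and for the following domains of finite type:

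- domains in $\mathbb C^2$ [NRSW];
- convex domains [MS];
- domains whose Levi form has comparable eigenvalues [Koe] or is locally diagonalizable [CD1];
- the geometrically separated domains of [CD2].

The diagonalizable class contains the decoupled boundaries of [NS]. In all these cases the relevant balls are essentially polydiscs in suitable coordinates.

The standard domains outside this framework are those defined by sums of squares of holomorphic functions, which go back to Kohn [Ko]. Their natural balls are analytic polyhedra, which can degenerate to singular and reducible varieties. The Bergman kernel can have logarithmic growth factors [Hb], and Du [Du] has recently shown that $\bar\partial$ need not have bounded solutions for bounded data. We shall see that this class nevertheless has a complete theory at the third level for the Szegő projection.

**1.2. A special case.** Let $M$ be the boundary of
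$$\{|w|^2+|z_1|^8+|z_1^2z_2|^2+|z_2|^8<1\}\subset\mathbb C^3 .$$
This domain is the preimage of the unit ball under $F=(w,z_1^4,z_1^2z_2,z_2^4)$. Write $\sigma$ for surface measure and $\lambda$ for the determinant of the Levi form. As a ball of radius $t$ about $p\in M$, take the part of $M$ in the *connected component* through $p$ of the preimage of a non-isotropic ball about $F(p)$. Our results then read as follows.

**Theorem.**

(a) *Every ball of radius $t\le1$ has $\lambda\sigma$-measure comparable to $t^3$.*

(b) *The Szegő projection of $L^2(\lambda\sigma)$ is a Calderón–Zygmund operator for these balls. It is bounded on $L^p(\lambda\sigma)$ for $1<p<\infty$.*

(c) *The Szegő projection of $L^2(\sigma)$ is unbounded on $L^p(\sigma)$ for every $p\ne2$.*

**1.3. Methods used.** Hörmander's estimate is not available for the Levi measure, and pointwise estimates for $\bar\partial$ are false. We proceed instead in three steps.

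(1) *Algebra.* For a finite polynomial map $G$ we construct one free resolution of $G_*\mathcal O$, together with a norm on it for each ellipsoid in the target. The resolution is exact on every ellipsoid with the same constants, and the norms vary polynomially with the ellipsoid. The reduced fiber theorem is what identifies these norms with the supremum norm on holomorphic functions.

(2) *Models.* The resolution transfers the problem to the Siegel domain in the target, where $\bar\partial$ can be solved with rapid decay. This yields a spectral gap for a local operator whose null space is the space of holomorphic functions. Decay of the model kernel follows, with constants depending only on the dimensions and the degree.

(3) *Transference.* At each point and scale, a model kernel gives an approximate reproducing formula on $M$. The errors are weakly singular integrals and are removed by iteration.

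**1.4. Previous work.** The Levi measure is the pseudohermitian volume of $M$. It is used for strongly pseudoconvex domains in [LS], and it is the boundary measure underlying the Hardy spaces of [PoS]. Finite preimages were studied in [DF], and the geometry of monomial polyhedra in [NP].

Several ideas are borrowed.

- The use of reduced limits is that of [AK], and ultraproducts are used for uniform bounds as in [DS].
- The diagram chase in Section 4 is modelled on cohomology with bounds [Hö, Ch. VII].
- Decay is deduced from a gap by the argument of Combes and Thomas [CT].
- Comparison with an explicit kernel is the method of Kerzman and Stein [KS].
- Testing on monomials, as in Section 8, is standard; see [Ze].

Quantitative questions about polynomial modules also arise in the Arveson–Douglas conjecture, of which proofs have recently appeared [BD], [DFT]. We use nothing from those papers.

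Our theorems concern the Szegő projection and not the inverse of $\Box_b$. We do not know whether they extend to all domains of finite type.

**1.5. Organization of the paper.** The results are stated in Section 2. Sections 3 and 4 carry out steps (1) and (2). Section 5 compares the geometry of $M$ with that of the models, and Sections 6 and 7 carry out step (3). Section 8 shows that the measure cannot be changed.

## 2. Definitions and statement of results

**2.1. Definitions.** Let $n\ge2$. A bounded domain $\Omega\subset\mathbb C^n$ with smooth boundary $M$ is a *finite preimage* if it has a defining function
$$r=\psi\circ F,\qquad dr\ne0\ \text{on } M .$$
Here $F$ is a holomorphic map with discrete fibers from a neighborhood of $\overline\Omega$ to $\mathbb C^N$, and $\psi$ is smooth and strictly plurisubharmonic near $F(\overline\Omega)$. Such a domain is pseudoconvex of finite type.

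The choice $\psi=|\zeta|^2-1$ gives the domains $\{\sum|F_j|^2<1\}$, including those of [Du]. The choice $F=\mathrm{id}$ gives the strongly pseudoconvex domains.

Fix a small connected neighborhood $U$ of $\overline\Omega$ such that these conditions hold near $\overline U$ and $r>0$ on $\overline U\setminus\overline\Omega$. Put $\delta=|r|$.

A *Levi measure* is $\mu=\theta\wedge(d\theta)^{n-1}$, where $\theta$ is any smooth positive multiple of $d^cr|_M$. Equivalently, $\mu$ is a smooth positive multiple of surface measure times the Levi determinant.

Let $A(\Omega)=\mathcal O(\Omega)\cap C(\overline\Omega)$, and let $H^p$ be its closure in $L^p(\mu)$. The *Szegő projection* $\mathcal S$ is the orthogonal projection of $L^2(\mu)$ onto $H^2$. We shall see that elements of $H^2$ extend holomorphically to $\Omega$, so that $H^2$ has a reproducing kernel $S(x,y)$.

For $a,a'\in F(\overline U)$ and $x,y\in U$ put
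$$\rho_0(a,a')=|\psi(a)|+|\psi(a')|+|a-a'|^2+|\partial\psi(a)\cdot(a'-a)|,$$
$$\rho(x,y)=\inf_\gamma\ \max_{u\in\gamma}\ \rho_0(F(x),F(u)),$$
where $\gamma$ ranges over the paths in $U$ from $x$ to $y$. Note that $\rho(x,y)\ge\delta(x)+\delta(y)$.

**2.2. Statement of results.** Let $\Omega$ be a finite preimage and $\mu$ a Levi measure.

**Theorem 2.2.1.** *The function $\rho$ is a quasi-metric on $M$, and there is an integer $m$ with $|x-y|^{2m}\lesssim\rho(x,y)\lesssim|x-y|$ on $M$. For $x\in M$ and $0<t\le1$,*
$$\mu\{y\in M:\rho(x,y)<t\}\approx t^n .$$

**Theorem 2.2.2.** *The kernel $S(x,y)=\overline{S(y,x)}$ extends continuously to $\overline\Omega\times\overline\Omega$ off the boundary diagonal. There are $c,\gamma>0$ such that*
$$|S(x,y)|\lesssim\rho(x,y)^{-n},$$
$$|S(x,y)-S(x',y)|\lesssim\Big(\frac{\rho(x,x')}{\rho(x,y)}\Big)^{\gamma}\rho(x,y)^{-n}\qquad\text{if }\rho(x,x')\le c\,\rho(x,y).$$

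**Theorem 2.2.3.**

(a) *$\mathcal S$ is a Calderón–Zygmund operator on $(M,\rho,\mu)$. It is bounded on $L^p(\mu)$ for $1<p<\infty$, is of weak type $(1,1)$, and maps $L^\infty$ to $BMO$.*

(b) *$\mathcal S$ preserves the class of functions with $|u(x)-u(y)|\lesssim\rho(x,y)^\alpha$, for $0<\alpha<\gamma$.*

(c) *For $1<p<\infty$, $\mathcal S$ projects $L^p(\mu)$ onto $H^p$, and $(H^p)^*=H^{p'}$.*

There is a counterpart for the Bergman projection. Let
$$J(r)=-\det\begin{pmatrix}r&r_{\bar k}\\ r_j&r_{j\bar k}\end{pmatrix}.$$

**Corollary 2.2.4.** *The orthogonal projection of $L^2(\Omega,J(r)\,dV)$ onto the closure of $A(\Omega)$ is bounded on $L^p(J(r)\,dV)$ for $1<p<\infty$, and is of weak type $(1,1)$.*

**Theorem 2.2.5.** *Let $a\ge0$, $a\ne1$, and let $1<p<\infty$, $p\ne2$. There is a polynomial sum-of-squares domain in $\mathbb C^3$ whose Szegő projection for the measure $\lambda^a\sigma$ is unbounded on $L^p(\lambda^a\sigma)$.*

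## 3. Division estimates for polynomial maps

Call a polynomial map $G:\mathbb C^n\to\mathbb C^N$ of degree at most $d$ *admissible* if, for each $i$, some power $x_i^{d_i}$ with $1\le d_i\le d$ is an affine function of $G(x)$. Such a map is proper, and the class is invariant under affine automorphisms of $\mathbb C^N$. Through $G$, the ring $\mathbb C[x]$ is a finite $\mathbb C[\zeta]$-module with a presentation of bounded size and degree.

In Sections 3 and 4, constants depend only on $n,N,d$ and on any parameters named. An *ellipsoid* is a set $B=\{\|\zeta\|_B<1\}$, where $\|\zeta\|_B=|A\zeta+a|$ with $A$ invertible. We write $sB=\{\|\zeta\|_B<s\}$.

**3.1. Tools.** By [He], the kernel of a map of $\mathbb C[\zeta]$-modules given by data of bounded size and degree is generated in bounded degree. We also use that $\mathcal O$ is flat over $\mathbb C[\zeta]$, and that $G_*\mathcal O=\mathcal O\otimes_{\mathbb C[\zeta]}\mathbb C[x]$.

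**Lemma 3.1.1.** *Let $\mathcal O^a\xrightarrow{\Phi}\mathcal O^b\xrightarrow{\Psi}\mathcal O^c$ be exact at $0$. There are arbitrarily small closed polydiscs $Q$ about $0$, and for each a constant $C$, with the following property. Suppose $\widetilde\Phi,\widetilde\Psi$ are holomorphic, close enough to $\Phi,\Psi$ on $Q$, and $\widetilde\Psi\widetilde\Phi=0$. Then for every $u$ holomorphic near $Q$ there is a holomorphic $v$ with $\widetilde\Psi v=\widetilde\Psi u$ and $\sup_Q|v|\le C\sup_Q|\widetilde\Psi u|$.*

*Proof.* Continue $\Psi,\Phi$ to a finite free resolution near $0$. Douady's theorem on privileged polydiscs [Do, §7] gives arbitrarily small $Q$ such that, over the Banach algebra of functions continuous on $Q$ and holomorphic inside, $\ker\Psi=\operatorname{im}\Phi$ and $\Psi$ has closed range. Thus $u=\Phi u'+u''$ with $\|u'\|\le C\|u\|$ and $\|u''\|\le C\|\Psi u\|$.

The function $u-\widetilde\Phi u'$ has the same image under $\widetilde\Psi$ as $u$. Its norm is at most $C\|\widetilde\Psi u\|+\frac12\|u\|$. Now iterate. ∎

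Fix a free ultrafilter on $\mathbb N$. Let $K$ be the corresponding ultrapower of $\mathbb C$, and $\mathfrak o\subset K$ the ring of bounded sequences. Then $K$ is algebraically closed, and $\mathfrak o$ is a valuation ring whose residue map to $\mathbb C$ is the limit. A polynomial over $K$ is a sequence of polynomials of bounded degree. Limits and the words "almost all $j$" refer to the ultrafilter. We need two published results.

**(V1)** A finitely generated $\mathfrak o[\zeta]$-module without $\mathfrak o$-torsion is finitely presented ([RG]; [St, Tag 053E]). It therefore has a resolution by finite free modules, and by flatness this resolution remains exact over the residue field.

**(V2)** Let $A_0\subset K[x_1,\dots,x_n]$ be a finitely generated $\mathfrak o$-algebra with $KA_0=K[x]$. There is an algebra $A$ with $A_0\subset A\subset K[x]$, finite over $A_0$, such that $A\otimes_{\mathfrak o}\mathbb C$ is reduced. This is the reduced fiber theorem ([BLR]; [Te, Theorem 3.5.5]). The spectrum of $A\otimes_{\mathfrak o}\mathbb C$ is empty or of pure dimension $n$ [St, Tag 00QK].

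**3.2. Two uniform estimates.** In this subsection $B$ is the unit ball.

**Lemma 3.2.1.** *Let $\mathcal M\subset\mathbb C[\zeta]^l$ be generated in degree at most $d$. There are at most $C=C(N,l,d)$ elements $g_i\in\mathcal M$, with $|g_i(\zeta)|\le(1+|\zeta|)^C$, such that every section $u$ of $\mathcal O\mathcal M$ on $B$ equals $\sum u_ig_i$ on $C^{-1}B$, with $u_i$ holomorphic and $|u_i|\le C\sup_B|u|$.*

*Proof.* Suppose that $\mathcal M_j$ violates this with $C=j$. The sequences of generators define a submodule $\mathcal M\subset K[\zeta]^l$. Apply (V1) to the quotient of $\mathfrak o[\zeta]^l$ by $\mathcal M\cap\mathfrak o[\zeta]^l$.

We obtain convergent polynomial matrices $\Phi_j,\Psi_j$ with $\Psi_j\Phi_j=0$ and with exact limit. The columns of $\Psi_j$ generate $\mathcal M_j$ for almost all $j$. By Cartan's Theorem B, $u$ lies in the range of $\Psi_j$ on $B$. Lemma 3.1.1 gives the required $u_i$ with constants independent of $j$, a contradiction. ∎

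**Lemma 3.2.2.** *For admissible $G$ there are at most $C$ polynomials $e_i$, with $|e_i|\le(1+|G|)^C$, such that every holomorphic $f$ on $G^{-1}(B)$ with $|f|\le1$ satisfies:*

(a) *$f=\sum(u_i\circ G)\,e_i$ on $G^{-1}(C^{-1}B)$, with $u_i$ holomorphic and $|u_i|\le C$;*

(b) *the oscillation of $f$ on any path in $G^{-1}(\eta B)$, $\eta\le C^{-1}$, is at most $C\eta^{1/C}$.*

*Proof.* Suppose that $G_j$ violates this with $C=j$, and regard the sequence as a map $G$ over $K$. Let $A_0$ be generated by the components of $G$ and by the $cx_i$, where $c\ne0$ is so small that $(cx_i)^{d_i}\in\mathfrak o[G]$. Take $A$ as in (V2). It is finite over $\mathfrak o[\zeta]$, so (V1) gives an exact sequence
$$\mathfrak o[\zeta]^{a'}\xrightarrow{\Phi'}\mathfrak o[\zeta]^{a}\xrightarrow{\Phi}\mathfrak o[\zeta]^{s}\xrightarrow{\pi}A\to0,\qquad \pi u=\sum u_i(G)e_i .$$
The $e_i$ are integral over $\mathfrak o[\zeta]$, so $|e_i|\lesssim(1+|G_j|)^C$ uniformly in $j$. For almost all $j$ they generate $\mathbb C[x]$. Their relations are generated in bounded degree, hence by the columns of $\Phi_j$.

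Let $X_j\subset\mathbb C^{N+s}$ be the image of the embedding $(G_j,e)$, and let $X\subset\mathbb C^{N+s}$ be the spectrum of $A\otimes\mathbb C$. Since $X$ is reduced, each polynomial vanishing on $X$ is a limit of polynomials vanishing on $X_j$. If $X$ has no point over $\zeta=0$, then the $G_j$ omit a fixed neighborhood of $0$ and the lemma holds trivially.

Otherwise choose linear coordinates $(\zeta',\zeta'')\in\mathbb C^n\times\mathbb C^{N-n}$ and a polydisc $Q'\times Q''\Subset B$ about $0$, such that $X$ has no point over $\overline{Q'}\times\partial Q''$. Then $W_j=G_j^{-1}(Q'\times Q'')$ is a branched covering of $Q'$, and so is the corresponding part $W$ of $X$.

Near a generic point $b\in Q'$, the set $W$ is a union of disjoint graphs. By the implicit function theorem, $X_j$ has at most one sheet near each of these graphs. The number $q$ of sheets of $W_j$ is therefore bounded, and we may take it constant and positive.

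It follows that $f$ satisfies a monic equation of degree $q$ with bounded holomorphic coefficients on $Q'$. On $G_j^{-1}(\eta B)$ its values lie in $q$ discs of radius $O(\eta^{1/q})$. This gives (b).

Next choose a linear form $e$ on $\mathbb C^{N+s}$ that separates the points of $W$ over $b$. Let $\Delta_j(\zeta')$ be its discriminant on $W_j$. The $\Delta_j$ are uniformly bounded, and their limit $\Delta$ has $\Delta(b)\ne0$. Lagrange interpolation gives
$$\Delta_jf=\sum_{i<q}a_i(\zeta')\,e^i$$
with bounded $a_i$. Since $e^i\in A$, we have $\Delta_jf=\pi_jv$ with $v$ uniformly bounded.

By Theorem B, $f=\pi_ju$ for some holomorphic $u$, and then $v=\Delta_ju+\Phi_ju'$ for some $u'$. Consider the complex formed by the two maps
$$(y,y')\mapsto(\Phi_jy,\ \Phi_j'y'-\Delta_jy),\qquad (u,u')\mapsto\Delta_ju+\Phi_ju' .$$
Its limit is exact at $0$. Indeed, $X$ is reduced and each of its local components covers an open subset of $Q'$, so $\Delta$ is not a zero divisor on $X$.

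By Lemma 3.1.1 we may take $u$ uniformly bounded on a fixed smaller polydisc. Applying $\pi_j$ and cancelling $\Delta_j$ gives (a), a contradiction. ∎

**3.3. A resolution with norms.**

**Proposition 3.3.1.** *For admissible $G$ there is a complex*
$$\mathcal O\otimes E_N\xrightarrow{D}\cdots\xrightarrow{D}\mathcal O\otimes E_0\xrightarrow{\pi}G_*\mathcal O,\qquad\dim E_k\le C,$$
*and for each ellipsoid $B$ a norm $|\cdot|_B$ on each $E_k$, with these properties.*

(i) *If $1+\|\zeta\|_{B'}\le\kappa(1+\|\zeta\|_B)$ for all $\zeta$, then $|\cdot|_B\le\kappa^C|\cdot|_{B'}$.*

(ii) *The maps $D$ and $\pi$ are pointwise bounded by $C$ over $B$.*

(iii) *A section over $B$ of $G_*\mathcal O$, or of the kernel at any stage before the last, that is bounded by $1$ has a preimage over $C^{-1}B$ bounded by $C$.*

*Proof.* Let $L_0$ be the constant of Lemma 3.2.2. Let $E_0$ be the space of polynomials $e$ for which
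$$|e|_B=\sup_x|e(x)|\,(1+\|G(x)\|_B)^{-L_0}$$
is finite. This space is independent of $B$, and its elements have degree at most $dL_0$.

Given $E_k$, let $E_{k+1}$ consist of the $E_k$-valued polynomials $g$ of degree at most $L_{k+1}$ that lie in the kernel at stage $k$. Put
$$|g|_B=\sup_\zeta|g(\zeta)|_B\,(1+\|\zeta\|_B)^{-L_{k+1}} .$$
The maps $\pi$ and $D$ are given by evaluation, so (i) and (ii) are clear.

For (iii), choose affine coordinates in which $B$ is the unit ball, and a basis of $E_k$ in which $|\cdot|_B$ is comparable to the Euclidean norm. At the first stage apply Lemma 3.2.2. At later stages the kernel is generated in bounded degree, and Lemma 3.2.1 applies. We take $L_{k+1}$ to be the constant it provides, which is independent of $B$. ∎

Finally we record a consequence of the Lelong–Jensen formula [De, Ch. III, §6]. Let $\beta=dd^c|\zeta|^2$, and let $G$ be any proper holomorphic map from an open set $W\subset\mathbb C^n$ into the unit ball. For holomorphic $f$,
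$$|f(x)|^2\le C_n\int_W|f|^2\,G^*\beta^n\qquad\text{if }|G(x)|\le\tfrac34. \tag{3.3.2}$$
If $G$ is a polynomial map of degree at most $d$, then also
$$\int_{|G|<1}G^*\beta^n\le C. \tag{3.3.3}$$
This follows by applying Bézout's theorem and the area formula to each $n$-tuple of components.

## 4. Analysis on the model domains

**4.1. A spectral gap.** Let $Y=\operatorname{Im}\zeta_N-|\zeta'|^2$ and $\mathbb U=\{Y>0\}$. For a large parameter $b$ put $\omega=-ib\,\partial\bar\partial\log Y$, and let $\tau$ be the distance defined by $\omega$.

The Heisenberg translations and dilations act affinely and simply transitively on $\mathbb U$. Let $B_a$ be the image of the Euclidean ball of radius $b^{-1/2}$ about $(0,i)$ under the group element taking $(0,i)$ to $a$. The following facts hold uniformly for large $b$.

- On $4B_a$, the metric $\omega$ is comparable to the flat metric for which $B_a$ is the unit ball, and $Y^b=|H_a|^2e^{O(1)}$ with $H_a$ holomorphic. Both statements hold with bounds on derivatives.
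- With $\tau=\tau(a,a')$,
$$1+\|\zeta\|_{B_{a'}}\le C(1+\tau)e^{C\tau/\sqrt b}\,(1+\|\zeta\|_{B_a}). \tag{4.1.1}$$
Indeed, the matrix of the group element relating $a$ to $a'$ differs from the identity by at most $e^{C\tau/\sqrt b}-1$.
- Balls of radius $\tau$ have volume at most $C(1+\tau)^{2N}e^{C\tau/\sqrt b}$.

Let $G$ be admissible. Give $X=G^{-1}(\mathbb U)$ the measure $G^*(Y^b\omega^n)$, and let $P$ be the orthogonal projection of $L^2(X)$ onto the holomorphic functions.

Fix a small $\eta=\eta(n,N,d)$, and let $a$ range over a maximal $\eta$-separated subset of $\mathbb U$. Let $\{\chi_a\}$ be a partition of unity with uniformly bounded derivatives and $\operatorname{supp}\chi_a\subset C\eta B_a$. Put $U_a=G^{-1}(B_a)$, and let $\Pi_a$ be the projection onto the holomorphic functions in $L^2(U_a)$. Define
$$\mathcal H=\sum_a(1_{U_a}-\Pi_a).$$
This operator is bounded and nonnegative, and its null space is the range of $P$.

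**Proposition 4.1.2.** *For $b\ge b_0$ we have $\|u-Pu\|^2\le C\langle\mathcal Hu,u\rangle$, with $C$ independent of $b$.*

*Proof.* We first solve $\bar\partial$ on $\mathbb U$ with values in $E_k$.

The weight $Y^b$ has curvature $\omega$, and the Ricci form is $-(N+1)\omega/b$. The Bochner–Kodaira–Nakano inequality [De, Ch. VII] therefore gives $\Box\ge\frac12$ on $(0,q)$-forms, $q\ge1$. Put $\mathcal N=\bar\partial^*\Box^{-1}$. Conjugating by $e^\Xi$, with $|d\Xi|$ small, shows that $\mathcal N$ has norm $O(e^{-c\tau(a,a')})$ from $L^2(B_{a'})$ to $L^2(2B_a)$.

Let $\mathcal N$ act componentwise on $E_k$-valued forms, and put $[v]_a=\sup_{B_a}Y^{b/2}|v|_{B_a}$. By (4.1.1) and Proposition 3.3.1(i), changing from $|\cdot|_{B_{a'}}$ to $|\cdot|_{B_a}$ costs a factor $C(1+\tau)^Ce^{C\tau/\sqrt b}$. For large $b$ this factor and the volume growth are both absorbed by $e^{-c\tau}$.

Now use the interior elliptic estimate for $\bar\partial+\bar\partial^*$. For smooth closed $v$ of positive degree we obtain
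$$\bar\partial\mathcal Nv=v,\qquad[\mathcal Nv]_a\le C\sum_{a'}e^{-c'\tau(a,a')}[v]_{a'} . \tag{4.1.3}$$
This operation is bounded on $\ell^2$. It will be applied at most $N$ times, starting from compactly supported forms, so for large $b$ all components that occur lie in $L^2$.

It suffices to prove the proposition for compactly supported $u$. Put $f_a=\Pi_au$ and $\varepsilon_a=\|u-f_a\|_{L^2(U_a)}$, so that $\sum\varepsilon_a^2=\langle\mathcal Hu,u\rangle$. Consider the tuples $(a_0,a_1,\dots)$ for which the supports of the $\chi_{a_i}$ have a common point. By (3.3.2),
$$Y^{b/2}|f_{a_1}-f_{a_0}|\lesssim\varepsilon_{a_0}+\varepsilon_{a_1}\qquad\text{over }\tfrac12B_{a_0}.$$

Apply Proposition 3.3.1(iii) repeatedly, multiplying by $H_{a_0}$ to remove the weight. We obtain holomorphic $E_k$-valued cochains $c^k_{a_0\dots a_{k+1}}$, $0\le k<N$, with
$$\pi c^0_{a_0a_1}=f_{a_1}-f_{a_0},\qquad Dc^{k+1}=\check\delta c^k,$$
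where $\check\delta$ is the Čech coboundary. The cochain $c^k$ is defined on $s_kB_{a_0}$, and there $Y^{b/2}|c^k|_{B_{a_0}}\lesssim\sum_i\varepsilon_{a_i}$. The radii $s_k$ depend only on $n,N,d$, and $\eta$ is chosen much smaller than all of them.

Define
$$u_k=\sum c^k_{a_0\dots a_{k+1}}\,\chi_{a_0}\,\bar\partial\chi_{a_1}\wedge\dots\wedge\bar\partial\chi_{a_{k+1}},\qquad u_N=0 .$$
Since $\sum\chi_a=1$, we have $\bar\partial u_k=Du_{k+1}$ and $\pi u_0=\bar\partial\sum\chi_af_a$. Set $v_N=0$, and descend by
$$v_k=\mathcal N(u_k-Dv_{k+1}).$$
By induction, each form to which $\mathcal N$ is applied is closed. Hence $\sum[v_0]_a^2\lesssim\sum\varepsilon_a^2$ by (4.1.3).

Since $\pi D=0$, the function $f=\sum\chi_af_a-\pi v_0$ is holomorphic on $X$. By (3.3.3), $\|u-f\|^2\lesssim\sum\varepsilon_a^2$. ∎

Call the connected components of the sets $U_a$ *cells*. Each $\Pi_a$ acts separately on each cell. So if $\Xi$ is bounded and has oscillation at most $c\le1$ on every cell, then $\|e^\Xi\mathcal He^{-\Xi}-\mathcal H\|\lesssim c$.

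The spectrum of $\mathcal H$ lies in $\{0\}\cup[C^{-1},C]$. Both $P$ and $\mathcal H^{-1}(I-P)$ are therefore integrals of the resolvent over a fixed circle about $0$. For $c\le c_1$, with $c_1$ independent of $b$, it follows that
$$\|e^\Xi Pe^{-\Xi}\|+\|e^\Xi\mathcal H^{-1}(I-P)e^{-\Xi}\|\le C. \tag{4.1.4}$$

**4.2. A reproducing formula.** Now let $G(z,w)=(h(z),w)$ be admissible, with $z\in\mathbb C^{n-1}$ and $h(0)=0$. Write
$$\xi=\operatorname{Re}w,\qquad\varphi=|h|^2,\qquad Y=\operatorname{Im}w-\varphi(z),\qquad\lambda^h_s=\det(\varphi_{j\bar k}+s\delta_{jk}).$$
Let $\ell(z)$ be the infimum of $\max\varphi$ over paths from $0$ to $z$. Thus $\{\ell<s\}$ is the component of $\{\varphi<s\}$ containing $0$. Applying (3.3.2) to $h$, and (3.3.3) to $h$ and to $(h,\sqrt s\,z)$, gives
$$\int_{\ell<s}\lambda_0^h\,dV\approx s^{n-1},\qquad\int_{\ell<s,\ |z|<1}\lambda^h_s\,dV\lesssim s^{n-1}. \tag{4.2.1}$$

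Fix a smooth function $\vartheta$ equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $T>0$ put
$$\chi=\vartheta(\varphi/T)\,\vartheta(\xi/T)\,\vartheta(\operatorname{Im}w/4T)$$
on $\{\ell<3T\}$, and $\chi=0$ elsewhere.

**Proposition 4.2.2.** *Given $L>n$, there is an integer $k\ge L$ such that each such $G$ admits a holomorphic function $\Gamma$ on $X$ with*
$$|\Gamma(z,w)|\lesssim Y^{L-k-n}\,(|w|+\ell(z))^{-L}$$
*and the following property. If $t\le cT$ and $f$ is holomorphic on $\Sigma=\{\ell<3T,\ |w|<12T,\ Y>-t\}$, then*
$$t^k\Big|\partial_w^kf(0,it)-\int_{Y=0}\chi f\,\overline{\Gamma(z,w+it)}\,\lambda_0^h\,dV(z)\,d\xi\Big|\lesssim\Big(\frac tT\Big)^{L-n}\sup_\Sigma|f| .$$

*Proof.* Take $b=k+n$. The measure on $X$ is then a constant times $Y^{k-1}\lambda_0^h\,dV$.

Let $o_s=(0,is)$, and let $\mathfrak d(x)$ be the infimum of $\max|w+is|$ over paths in $X$ from $o_s$ to $x$. Then $\mathfrak d\gtrsim s+|w|+\ell(z)$. On each $B_a$ the function $\log|w+is|$ oscillates by $O(b^{-1/2})$, so $\log\mathfrak d$ does the same on each cell.

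Fix $k$ so large that (4.1.4) applies to truncations of $\pm L\log\mathfrak d$. Together with (3.3.2), this shows that the kernel $\mathcal B$ of $P$ satisfies
$$|\mathcal B(x,o_s)|\lesssim(sY(x))^{-b/2}\,(s/\mathfrak d(x))^L .$$
The kernel is invariant under translations in $\xi$. Hence $\mathcal B((z,w),o_s)=\Gamma_0(z,w+is)$ for a single holomorphic function $\Gamma_0$ on $X$. Writing $\Gamma_0(z,w)=\mathcal B((z,w-iY/2),o_{Y/2})$ gives the stated bound for $\Gamma_0$.

Suppose $|f|\le1$, and put $u=\chi\,\partial_w^kf$. Cauchy's estimate gives $|u|\lesssim(Y+t)^{-k}$, so $\|u\|^2\lesssim T^nt^{-k}$. The function $\mathcal Hu$ is supported on cells that meet $\{\chi\ne1\}$. On these, $\mathfrak d\gtrsim T$, where we take $s=t$. Since $u-Pu=\mathcal H^{-1}(I-P)\mathcal Hu$, (4.1.4) and (3.3.2) give
$$|u(o_t)-Pu(o_t)|\lesssim t^{-b/2}(t/T)^L\|u\|\lesssim t^{-k}(t/T)^{L-n}.$$

In the integral for $Pu(o_t)$, integrate by parts $k$ times in $w$, noting that $\partial_w\overline{\Gamma_0}=0$. Only the last integration produces a boundary term. It is the integral in the statement, with $\Gamma$ a constant multiple of $\Gamma_0$.

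The remaining term contains $\partial_w^k(\chi Y^{k-1})$. This is $O(T^{-1})$ and is supported where $|w|\ge T$. By (4.2.1) the term is $O(T^{-1}\cdot t^{L-k-n}T^{-L}\cdot T^{n+1})$, as required. ∎

## 5. Geometry on $M$

From now on constants may depend on $\Omega$, $F$, $\psi$ and $\mu$.

**5.1. The quasi-metric.** Since $\partial\psi$ is Lipschitz, $\rho_0$ is quasi-symmetric and satisfies a quasi-triangle inequality. Reversing and concatenating paths gives the same for $\rho$.

There is an integer $m$ such that, for all paths $\gamma$ in $U$,
$$\operatorname{diam}\gamma\lesssim(\operatorname{diam}F(\gamma))^{1/m}. \tag{5.1.1}$$
Indeed, each coordinate locally satisfies a monic equation of degree at most $m$ with coefficients holomorphic in $F$. Its values on $\gamma$ therefore lie in $m$ discs of radius $O((\operatorname{diam}F(\gamma))^{1/m})$, and they form a connected set. Compactness makes this uniform.

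The inequalities $|x-y|^{2m}\lesssim\rho(x,y)\lesssim|x-y|$ on $M$ follow. We put $\epsilon=1/(2m)$.

**5.2. The model at a boundary point.** Let $p\in M$. Let $\zeta_N$ be $-i$ times the Levi polynomial of $\psi$ at $F(p)$. Complete it by affine coordinates $\zeta'$ so that
$$\psi=-\operatorname{Im}\zeta_N+|\zeta'|^2+O(|\zeta'||\zeta_N|+|\zeta_N|^2+|\zeta'|^3).$$
Put $w=\zeta_N\circ F$. Let $z$ be the orthogonal projection of $x-p$ on the complex tangent space at $p$.

Because $dr\ne0$, the functions $(z,w)$ are coordinates near $p$, uniformly in $p$. In them $F=(f_0(z,w),w)$, and $M$ is a graph $\operatorname{Im}w=\phi(z,\xi)$. On $M$ we write $d\mu=\lambda(z,\xi)\,dV(z)\,d\xi$.

Define $h(z)$ by taking the Taylor polynomial of degree $2m$ of $f_0(z,0)$ and adjoining the components $z_j^{2m+1}$, $1\le j<n$. Then $(h(z),w)$ is admissible, with degree and dimensions independent of $p$. We use the notation of Section 4.2 for this map, and set
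$$R=|w|+\ell(z),\qquad\Lambda_s(x)=\det\big(dF(x)^*dF(x)+sI\big).$$
Since $dF$ is Lipschitz, $\Lambda_s(x)\approx\Lambda_s(x')$ when $|x-x'|\lesssim\sqrt s$. Also $s^n\le\Lambda_s\le\Lambda_{\kappa s}\le\kappa^n\Lambda_s$ for $\kappa\ge1$.

**Lemma 5.2.1.** *If $\rho(p,x)$ or $R$ is small, then the following hold at $x=(z,w)$.*

(a) *$\rho(p,x)\approx R$ and $|z|\lesssim R^\epsilon$.*

(b) *$|r+Y|\lesssim R^{3/2}$. On $M$, $|\phi-\varphi|\lesssim R^{3/2}$ and $|\phi_\xi|\lesssim R^{1/2}$.*

(c) *$\Lambda_s(x)\approx\lambda_s^h(z)$ for $R\le s\le1$.*

(d) *On $M$, $|\lambda-c_p\lambda_0^h|\lesssim R^\epsilon\lambda_R^h$, with a constant $c_p\approx1$.*

(e) *On $M$, $\lambda\lesssim\Lambda_s$ and $|\partial_\xi\lambda|\lesssim s^{-1/2}\Lambda_s$ for $0<s\le1$.*

*Proof.* In the chart, $\rho_0(F(p),F(x))\approx|w|+|f_0|^2$. Extending $f_0$ by zero components, we have
$$|f_0-h|\lesssim|w|+|z|^{2m+1},\qquad|\partial_zf_0-dh|\lesssim|w|+|z|^{2m}. \tag{5.2.2}$$

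Suppose $|w|+|f_0|^2\le t$ along a path from $p$. Then $|z|\lesssim t^\epsilon$ on it by (5.1.1), so $\varphi\lesssim t$.

Conversely, suppose $\varphi\le t$ along a path from $z=0$. The adjoined components give $|z|^{2m+1}\le\sqrt t$. Hence $|f_0(z,0)|^2\lesssim t$, and (5.1.1) again gives $|z|\lesssim t^\epsilon$. Following this path by a segment in the $w$-variable proves (a).

Both right sides of (5.2.2) are now $O(R)$, and $|f_0|\lesssim R^{1/2}$. The expansion of $\psi$ gives (b). Since $\Lambda_s\approx\det(\partial_zf_0^*\,\partial_zf_0+s)$, we also get (c).

The density $\lambda$ is a smooth positive multiple of $\det\mathcal L$, where $\mathcal L(v)$ is the Levi form on the vector $(v,-r_zv/r_w)$. We have $|r_zv|\lesssim R^{1/2}|\partial_zf_0\,v|$. Therefore $\mathcal L(v)=(1+O(R^{1/2}))|\partial_zf_0\,v|^2$, and by (5.2.2),
$$\big|\mathcal L(v)-|dh\,v|^2\big|\lesssim R^{1/2}\big(|dh\,v|^2+R|v|^2\big).$$
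Taking determinants gives (d).

Finally, $\det(\mathcal L+s)\approx\Lambda_s$. The matrix $\mathcal L$ is smooth and nonnegative, so Taylor's formula at $\xi\pm c\sqrt s$ gives $\pm\partial_\xi\mathcal L\lesssim s^{-1/2}(\mathcal L+s)$. This yields (e). ∎

*Proof of Theorem 2.2.1.* It remains to estimate the measure of small balls. By (a) and (b), the ball of radius $t$ about $p$ lies between the parts of $M$ over two sets of the form $\{\ell<Ct,\ |\xi|<Ct\}$. By (d) and (4.2.1), each of these has measure comparable to $t^n$, with an error $O(t^{n+\epsilon})$. ∎

**5.3. A measure for the errors.** On $\Omega$ define
$$d\nu=\delta^{\epsilon-1}\Lambda_\delta\,dV .$$
For $x\in\overline\Omega$ we have
$$\nu\{y:\rho(x,y)<t,\ \delta(y)<\eta\}\lesssim t^n\min(t,\eta)^\epsilon. \tag{5.3.1}$$
Indeed, for small $t$ the set is empty or lies in $\{\rho(p,\cdot)<Ct\}$ for some $p\in M$. There $\Lambda_\delta\lesssim\lambda_t^h$, and (4.2.1) applies. For other $t$ the bound is clear.

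Let $p_t$ be the point with coordinates $(0,it)$. It depends smoothly on $(p,t)$, and for $0\le t\le t_0$ these points fill a collar. Moreover $\delta(p_t)\approx t$ and $\rho(p_t,x)\approx t+\rho(p,x)$.

## 6. Transference from the models to $M$

**6.1. Boundary integrals.** In a chart write $f_s(z,\xi)=f(z,\xi+i\phi+is)$.

**Lemma 6.1.1.** *Let $f\in A(\Omega)$, and let $\Psi\in C^1(M)$ be supported in the chart. For small $s$,*
$$\Big|\int\Psi\,(f_s-f)\,d\mu\Big|\lesssim\|\Psi\|_{C^1}\int_{\delta<Cs}|f|\,d\nu .$$
*Consequently $|\int_M\Psi f\,d\mu|\lesssim\|\Psi\|_{C^1}\|f\|_{L^1(\nu)}$ for every $\Psi\in C^1(M)$.*

*Proof.* We have $\partial_sf_s=i(1+i\phi_\xi)^{-1}\partial_\xi f_s$. Integrate by parts in $\xi$, use Lemma 5.2.1(e) and $s^{-1/2}\le s^{\epsilon-1}$, and integrate in $s$. For the last assertion, use a partition of unity and a fixed $s$. ∎

**6.2. The formula at one scale.** Take $L=20n$ in Proposition 4.2.2. This fixes $k$. Put
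$$\kappa_{p,t}(x)=t^2\rho(p_t,x)^{-n-2},$$
and note that $\kappa_{p,t}\gtrsim t^2$ on $\overline\Omega$.

**Proposition 6.2.1.** *For $p\in M$ and $0<t\le t_0$ there is $g_{p,t}\in A(\Omega)$ with $|g_{p,t}|\lesssim\kappa_{p,t}$ such that, for all $f\in A(\Omega)$,*
$$\big|t^k\partial_w^kf(p_t)-\langle f,g_{p,t}\rangle_{L^2(\mu)}\big|\lesssim\int_\Omega\kappa_{p,t}\,|f|\,d\nu .$$

*Proof.* It suffices to prove this with $p_{3t}$ in place of $p_t$. Take $T=t^{3/4}$. On the region $R\lesssim T$, Lemma 5.2.1(b) gives $|r+Y|=o(t)$. Put
$$g_0(z,w)=c_p^{-1}t^k\,\Gamma(z,w+3it),\qquad\Theta=1+R/t .$$
Where $Y>-9t/4$, Proposition 4.2.2 and Cauchy's estimate give
$$|g_0|+t|\partial_wg_0|\lesssim t^{-n}\Theta^{-L}. \tag{6.2.2}$$
By Lemma 5.2.1(a), $\kappa_{p,t}\approx t^{-n}\Theta^{-n-2}$ on this region.

*Step 1. Correction to a holomorphic function.* The function $\chi g_0$ is smooth on the pseudoconvex set $\{r<t\}$. The form $\bar\partial(\chi g_0)$ is supported where $\Theta\gtrsim t^{-1/4}$, so its $C^1$ norm is $O(t^{L/4-n-2})$.

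Hörmander's theorem, followed by interior estimates on balls of radius $ct$, gives $v$ with
$$\bar\partial v=\bar\partial(\chi g_0),\qquad\|v\|_{C^1(\overline\Omega)}\lesssim t^{L/4-2n-3}\le t^2 .$$
Put $g_{p,t}=\chi g_0-v$. It has the required size. By Lemma 6.1.1, $|\langle f,v\rangle|\lesssim t^2\|f\|_{L^1(\nu)}$.

*Step 2. Moving the contour.* On both $M$ and $\{Y=0\}$, the cutoff $\chi$ is the same function of $(z,\xi)$. For $0\le s\le2t$ let
$$I(s)=\int\chi\,f(z,\xi+i\phi+is)\,\overline{g_0(z,\xi+i\phi-is)}\,\lambda\,dV(z)\,d\xi .$$
Then $I(0)=\langle f,\chi g_0\rangle$. Differentiation gives
$$I'(s)=\int\frac{i\chi\lambda}{1+i\phi_\xi}\Big(\partial_\xi(f\bar g_0)+2i\phi_\xi\,f\,\overline{\partial_wg_0}\Big)\,dV(z)\,d\xi .$$

Integrate the first term by parts. We have $|\partial_\xi\chi|\lesssim\Theta^3$, since $T^{-1}=(T/t)^3$. We also have $|\phi_\xi|/t\lesssim t^{-1/2}\Theta^{1/2}$. With (6.2.2) and Lemma 5.2.1(e), this gives
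$$|I'(s)|\lesssim\int t^{-n}\Theta^{3-L}\,|f_s|\,s^{-1/2}\Lambda_s\,dV(z)\,d\xi .$$
Hence $|I(2t)-I(0)|\lesssim\int\kappa_{p,t}|f|\,d\nu$.

*Step 3. Passing to the model.* Let $I^0$ be obtained from $I(2t)$ by replacing $\phi$ with $\varphi$ and $\lambda$ with $c_p\lambda_0^h$. By Lemma 5.2.1, the difference $|\phi-\varphi|$ is $o(t)$, and
$$|\phi-\varphi|\lesssim t^{3/2}\Theta^{3/2},\qquad|\lambda-c_p\lambda_0^h|\lesssim t^\epsilon\Theta^{n+1}\Lambda_t .$$

Let $f^*$ be the mean of $|f|$ over the $w$-disc of radius $t$ about $\xi+i\phi+2it$. It controls $|f|$ and $t|\partial_wf|$ between the two contours. Thus
$$|I(2t)-I^0|\lesssim\int t^{\epsilon-n}\Theta^{n+2-L}f^*\,\Lambda_t\,dV(z)\,d\xi\lesssim\int\kappa_{p,t}|f|\,d\nu .$$
In the last inequality we used that $\delta\approx t$ on these discs.

*Step 4. The model formula.* Apply Proposition 4.2.2 to $f(z,w+2it)$. The translate of $\Sigma$ lies in $\Omega\cap\{\delta\ge t/2\}$. There $|f|\lesssim t^{-3n}\|f\|_{L^1(\nu)}$, by the mean value inequality and $\Lambda_\delta\ge\delta^n$. Therefore
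$$|t^k\partial_w^kf(p_{3t})-I^0|\lesssim t^{(L-n)/4-3n}\|f\|_{L^1(\nu)}\le t^2\|f\|_{L^1(\nu)} .$$
Adding the four errors completes the proof. ∎

## 7. Estimates for the Szegő kernel

**7.1. An integral inequality.** Put
$$\mathcal Kf(x)=\int_\Omega\rho(x,y)^{-n}|f(y)|\,d\nu(y).$$
Dyadic summation of (5.3.1) gives, for small $\eta$,
$$\int_{\delta(x)<\eta}\rho(x,y)^{-n}\,d\nu(x)\lesssim\eta^\epsilon\log(1/\eta). \tag{7.1.1}$$
It also gives
$$\mathcal K\big(\rho(\cdot,y)^{-\beta}\big)\lesssim\rho(\cdot,y)^{-\beta+\epsilon/2}\qquad(\epsilon/2\le\beta\le n). \tag{7.1.2}$$
For the latter, treat separately the points near $x$, those near $y$, and the rest.

Apply Taylor's formula to $t\mapsto f(p_t)$ at $t_0$. The Taylor polynomial is $O(\|f\|_{L^1(\nu)})$, and $\int_s^{t_0}\kappa_{p,t}\,dt/t\lesssim\rho(p_s,\cdot)^{-n}$. So Proposition 6.2.1 yields
$$|f(p_s)|\lesssim\int_s^{t_0}|\langle f,g_{p,t}\rangle|\,\frac{dt}t+\mathcal Kf(p_s). \tag{7.1.3}$$
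Outside the collar we have simply $|f|\lesssim\mathcal Kf$.

**Lemma 7.1.4.** *For $f\in A(\Omega)$ and compact $E\subset\Omega$,*
$$\sup_E|f|\le C_E\|f\|_{L^2(\mu)},\qquad\|f\|_{L^1(\nu)}\lesssim\|f\|_{L^2(\mu)} .$$

*Proof.* Since $r$ and $|f|^2$ are plurisubharmonic, Stokes' theorem gives
$$\int_\Omega|f|^2(dd^cr)^n\le\int_M|f|^2\,d^cr\wedge(dd^cr)^{n-1}.$$
The form $dd^cr$ is comparable to the pullback by $F$ of the Euclidean form, and $F$ is locally proper. So (3.3.2) gives the first estimate.

By (7.1.3),
$$|f(x)|\lesssim\int_M\rho(x,\cdot)^{-n}|f|\,d\mu+\mathcal Kf(x).$$
Integrate over $\{\delta<\eta\}$ and use (7.1.1). For small $\eta$ the last term contributes at most $\frac12\|f\|_{L^1(\nu)}$, which can be absorbed. The first estimate controls the integral over $\{\delta\ge\eta\}$. ∎

Elements of $H^2$ therefore extend holomorphically to $\Omega$. Lemma 6.1.1, Proposition 6.2.1 and (7.1.3) remain valid for them by continuity. In particular, each $f\in H^2$ is the weak boundary limit of its extension.

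**7.2. Proof of Theorem 2.2.2.** Let $y\in\Omega$ and $S_y=S(\cdot,y)$. Since $\langle S_y,g\rangle=\overline{g(y)}$ for $g\in A(\Omega)$, (7.1.3) becomes
$$|S_y|\lesssim\rho(\cdot,y)^{-n}+\mathcal KS_y . \tag{7.2.1}$$

*The size estimate.* By (7.1.2), the $4mn$-th iterate of $\mathcal K$ has a bounded kernel. Iterating (7.2.1) therefore gives
$$|S_y|\lesssim\rho(\cdot,y)^{-n}+\|S_y\|_{L^1(\nu)} .$$
Integrating (7.2.1) over a thin collar, as in Lemma 7.1.4, gives
$$\|S_y\|_{L^1(\nu)}\lesssim1+\sup_E|S_y|$$
for a fixed compact set $E\subset\Omega$.

If $y\in E$, the right side is bounded by Lemma 7.1.4. So $S$ is bounded on $\Omega\times E$, and by symmetry on $E\times\Omega$. Thus $\|S_y\|_{L^1(\nu)}\lesssim1$ for all $y$, and $|S(x,y)|\lesssim\rho(x,y)^{-n}$.

*Regularity in the normal direction.* Let $p\in M$ and $R=\rho(p,y)$. Insert the size estimate in Proposition 6.2.1. For $t\le cR$, (5.3.1) gives
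$$|t^k\partial_w^kS_y(p_t)|\lesssim\kappa_{p,t}(y)+\int\kappa_{p,t}\,\rho(\cdot,y)^{-n}d\nu\lesssim(t/R)^\epsilon R^{-n}.$$
At $t=cR$, Cauchy's estimate bounds the $j$-th derivative by $CR^{-n-j}$. Integrating $k$ times, we obtain
$$|S_y(p_s)-S_y(p_t)|\lesssim(t/R)^\epsilon R^{-n}\qquad(0<s\le t\le cR). \tag{7.2.2}$$

*Regularity in the other directions.* Let $p'\in M$ satisfy $\rho(p,p')\le\eta$, with $\eta/R$ small, and put $t=\sqrt{\eta R}$. In the model at $p$, consider the ellipsoid
$$B=\{|\zeta'|^2/t+|\zeta_N-it|^2/t^2<1/16\}.$$
By Lemma 5.2.1, the component of its preimage through $p_t$ lies in $\Omega$, and $|S_y|\lesssim R^{-n}$ there. Extend $S_y$ by zero to the other components.

Let $q$ be the point obtained from $p'$ by adding $it$ to $w$. By Lemma 5.2.1(a), it is joined to $p_t$ by a path over $C(\eta/t)^{1/2}B$. Lemma 3.2.2(b) then gives
$$|S_y(q)-S_y(p_t)|\lesssim(\eta/t)^cR^{-n}.$$

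The function $w$ and the normal direction depend smoothly on the base point, so $|q-p'_t|\lesssim t|p-p'|\lesssim t\eta^\epsilon$. Cauchy's estimate gives $|S_y(q)-S_y(p'_t)|\lesssim\eta^\epsilon R^{-n}$.

Combining these two bounds with (7.2.2) at $p$ and at $p'$, we find $\gamma>0$ such that
$$|S_y(p_s)-S_y(p'_{s'})|\lesssim(\eta/R)^\gamma R^{-n}\qquad(s,s'\le\eta).$$
Any $x,x'$ with $\rho(x,x')\le c\rho(x,y)$ have this form, with $\eta\approx\rho(x,x')$ and $R\approx\rho(x,y)$. This proves the second estimate in $\Omega$. By symmetry it holds in both variables, and the continuous extension follows. ∎

**7.3. Proof of Theorem 2.2.3.** For $x\in\Omega$ we have $\mathcal Su(x)=\int_MS(x,y)u(y)\,d\mu(y)$. By Theorem 2.2.2 and Lemma 6.1.1, the same formula holds for almost every $x\in M$ outside the support of $u$.

Thus $\mathcal S$ is bounded on $L^2$ and has a standard kernel on a space of homogeneous type. Part (a) follows from Calderón–Zygmund theory [CW].

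Let $u$ be as in (b). Suppose $x,x'\in\Omega$ have depth comparable to $t$ and lie within $\rho$-distance $Ct$ of $p\in M$. Since $\mathcal S1=1$,
$$|\mathcal Su(x)-\mathcal Su(x')|\le\int|S(x,y)-S(x',y)|\,|u(y)-u(p)|\,d\mu(y)\lesssim t^\alpha .$$
Summing over dyadic depths shows that $\mathcal Su\in A(\Omega)$ and proves (b).

In particular, $\mathcal S$ maps smooth functions into $A(\Omega)$. Its range in $L^p$ is therefore $H^p$. As $\mathcal S$ is self-adjoint, (c) follows. ∎

*Proof of Corollary 2.2.4.* The domain $\{r(x)+|u|^2<0\}\subset\mathbb C^{n+1}$ is a finite preimage under $(F,u)$. The Levi measure of this defining function is a constant times $J(r)\,dV(x)\,d\arg u$.

Its Szegő projection commutes with rotations in $u$. On rotation-invariant functions it is the projection in the corollary. Apply Theorem 2.2.3. ∎

## 8. Examples

We prove Theorem 2.2.5. For an integer $q\ge1$ put $A=q+3$ and
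$$\varphi=|z_1|^{2A}+|z_1^{q+1}z_2|^2+|z_2|^{2A},\qquad\Omega_q=\{|w|^2+\varphi(z)<1\}.$$
The measure $\lambda^a\sigma$ is invariant under the torus. It is comparable to $(\det\varphi_{j\bar k})^a\,dV(z)\,d\arg w$.

Let $f=w^kz^\alpha$. Composing the Szegő projection with averaging against the character of $f$ gives the orthogonal projection onto $\mathbb Cf$. So the norm of the Szegő projection on $L^p$ is at least
$$\|f\|_p\,\|f\|_{p'}\,/\,\|f\|_2^2 . \tag{8.1}$$

Let $s=k^{-1/2}\to0$, and write $|z_j|=s^{v_j}$. The region $\varphi\lesssim s^2$ corresponds to the polygon
$$v_1\ge1/A,\qquad v_2\ge1/A,\qquad(q+1)v_1+v_2\ge1 .$$
Its vertices are
$$v'=\Big(\frac1A,\frac2A\Big),\qquad v''=\Big(\frac{q+2}{A(q+1)},\frac1A\Big).$$
A dyadic decomposition in $|z_1|$ and $|z_2|$ shows that, for $\beta_1,\beta_2\ge0$ and $c>0$,
$$\int|z_1|^{\beta_1}|z_2|^{\beta_2}(1-\varphi)_+^{ck}\,dV=s^{\min_{v\in\{v',v''\}}[(\beta_1+2)v_1+(\beta_2+2)v_2]+o(1)} .$$

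The determinant $\det\varphi_{j\bar k}$ is a sum of monomials in $|z_1|,|z_2|$ with positive coefficients. At both vertices it has size $s^4|z_1z_2|^{-2}$. Hence $\|f\|_p=s^{l(1/p)+o(1)}$, where $l=\min(l_{v'},l_{v''})$ and
$$l_v(\tau)=\alpha\cdot v+\tau\big(4a+2(1-a)(v_1+v_2)\big).$$
The difference of these two affine functions is
$$l_{v'}(\tau)-l_{v''}(\tau)=\frac{(q+1)\alpha_2-\alpha_1+2q(1-a)\tau}{A(q+1)} .$$

Choose $q$ so that $2q\,|1-a|\,|1/p-1/p'|>1$. The expression $(q+1)\alpha_2-\alpha_1$ takes every integer value. We can therefore choose $\alpha$ so that the difference vanishes strictly between $1/p$ and $1/p'$.

The function $l$ is then concave and not affine on that interval, so $l(1/p)+l(1/p')<2l(1/2)$. Thus (8.1) tends to infinity with $k$, which proves Theorem 2.2.5.

When $a=0$, take $q=1$ and $\alpha=(1,0)$. The difference then vanishes at $\tau=1/2$, so this one domain serves for every $p\ne2$. This is assertion (c) of Section 1.2. ∎
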